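\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Cp}{{\mathbb C_p}}
\newcommand{\Gm}{\mathbb G_m}
\renewcommand{\H}{\mathrm H}
\renewcommand{\O}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\Kb}{{\overline K}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\gb}{\mathrm{gb}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\ev}{ev}
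\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\rsw}{rsw}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Wild Brauer classes in arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth proper variety over a $p$-adic field with $h=\dim \H^0(X,\Omega^2)>0$. With no hypothesis on the reduction of $X$, we construct, after a finite extension, $h$ Brauer classes of $p$-power order whose joint evaluation map takes every value in $(\frac1p\Z/\Z)^h$ over all further finite extensions. Hence, for a smooth proper variety over a number field with a non-zero $2$-form, every finite place is potentially relevant to the Brauer--Manin obstruction. Ambrosi, Newton and Pagano produced one such class, of order $p$, assuming good reduction and an equality of Hodge numbers. We show that order $p$ cannot be achieved in general without their assumption on Hodge numbers. For good reduction we bound the order in terms of the different of the base field, show that the bound is attained for every $p$, and determine up to a finite group the classes whose evaluation is eventually constant.
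\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Throughout, $K$ is a finite extension of $\Q_p$ with residue field $k$, and $X$ is a smooth proper geometrically integral variety over $K$. We put $h=\dim_K\H^0(X,\Omega^2)$. This paper studies how the $2$-forms of $X$ force its Brauer classes to vary on $p$-adic points.

\subsection{Brauer classes with large evaluation maps}
\subsubsection{Main results}
For finite extensions $F/L/K$ and $\A\in\Br(X_L)$, write $\ev^F_\A\colon X(F)\to\Br(F)=\Q/\Z$ for the evaluation map. Suppose that $h>0$, that $X$ has a smooth proper model, and that the two fibres of this model have the same Hodge numbers. Ambrosi, Newton and Pagano \cite[Theorem 1.1.1]{ANP} prove that there are then $L$ and $\A\in\Br(X_L)[p]$ such that $\ev^F_\A$ maps onto $\Br(F)[p]$ for every $F/L$. They leave open whether the hypothesis on Hodge numbers is needed \cite[Remark 1.1.4]{ANP}.

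We remove both hypotheses on the reduction, at the cost of a larger order, and show that this cost cannot be avoided. Let $v$ be the valuation with $v(p)=1$, let $\mathfrak d_K$ be the different of $K/\Q_p$, and set
\[
c_K=\Big\lfloor\, 2v(\mathfrak d_K)+\frac{2}{p-1}+v(2)\Big\rfloor .
\]

\begin{theorem}\label{thm:main}
Assume that $h>0$. There is an integer $c\ge0$ with the following property. For each $n\geq1$ there are a finite extension $L/K$ and classes $\A_1,\dots,\A_h\in\Br(X_L)[p^{n+c}]$ such that, for every finite extension $F/L$, the image of
\[
(\ev^F_{\A_1},\dots,\ev^F_{\A_h})\colon X(F)\longrightarrow\Br(F)^h
\]
contains $\Br(F)[p^n]^h$. If $X$ has a smooth proper model over $\O_K$, with special fibre $Y$, then the image can be made equal to $\Br(F)[p^n]^h$, and:
\begin{enumerate}
\item one can take $c=c_K$;
\item one can take $c=0$ if $\dim_k\H^j(Y,\Omega^i)=\dim_K\H^j(X,\Omega^i)$ whenever $i+j=2$.
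\end{enumerate}
\end{theorem}

Part (2) with $n=1$ already strengthens the theorem of \cite{ANP}: it uses only three Hodge numbers, and it gives $h$ jointly surjective classes of order $p$ instead of one.

Following \cite{ANP}, call a class in $\Br(X_\Kb)$ \emph{geometrically boring} if it descends to a class over some finite extension $L$ whose evaluation is constant over every finite $F/L$. After enlarging $L$, the constant is zero. These classes form a subgroup $\Br(X_\Kb)^{\gb}$. The next theorem shows that $c$ cannot be omitted, and that the bound in (1) is attained.

\begin{theorem}\label{thm:sharp}
Let $p$ be any prime and $N\ge2$.
\begin{enumerate}
\item For each $d\ge3$ there are a finite unramified extension $K$ of $\Q_p(\mu_{p^N})$ and a smooth projective $K$-variety $X$ of dimension $d$, with good reduction and $h>0$, such that every class in $\Br(X_\Kb)[p^{c_K}]$ is geometrically boring. Here $c_K=2N+v(2)$.
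\item There is a smooth projective surface $X$ over $K=\Q_p(\mu_{p^N})$ with $h=1$ such that every class in $\Br(X_\Kb)[p^N]$ is geometrically boring.
\end{enumerate}
\end{theorem}

In particular, for every $p$, the theorem of \cite{ANP} becomes false if its hypothesis on Hodge numbers is deleted.

The number of classes is governed by the Hodge--Tate map
\[
\HT\colon\H^2(X_\Kb,\Q_p(1))\longrightarrow\H^0(X_\Cp,\Omega^2)(-1).
\]
Let $r$ be the $\Q_p$-dimension of its image. The image spans the target over $\Cp$, so $r\ge h$.

\begin{theorem}\label{thm:corank}
The first assertion of Theorem \ref{thm:main} holds with $r$ classes in place of $h$. If $X$ has good reduction, then $r$ is the largest possible number; more precisely,
\[
\Br(X_\Kb)/\Br(X_\Kb)^{\gb}\simeq(\Q_p/\Z_p)^r\oplus(\text{a finite $p$-group}).
\]
\end{theorem}

\subsubsection{Global application}
Let $Z$ be a smooth proper geometrically integral variety over a number field. A place is \emph{potentially relevant} to the Brauer--Manin obstruction if, over some finite extension, some Brauer class of $Z$ has non-constant evaluation at a place above it.

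\begin{corollary}\label{cor:global}
If $\H^0(Z,\Omega^2)\ne0$, then every finite place is potentially relevant to the Brauer--Manin obstruction to weak approximation on $Z$.
\end{corollary}

\subsubsection{Comparison with previous results}
Corollary \ref{cor:global} was proved for places of good ordinary reduction by Bright and Newton \cite[Theorem C]{BN}, and for all but finitely many places in \cite[Corollary 1.1.3]{ANP}. Neither result covers places of bad reduction. For an abelian variety of dimension $g\ge 2$ with good reduction, Theorem \ref{thm:main}(2) gives $\binom g2$ independent classes of order $p$. The bound in \cite[\S1.4]{ANP} is $2g-1-e$, and it requires positive $p$-rank $e$ and a polarisation of degree prime to $p$.

The idea of using global forms to show that mod $p$ classes survive near the generic point of the special fibre goes back to Bloch and Esnault \cite{BE}. Farb, Kisin and Wolfson \cite[\S2.2]{FKW} proved that, for good reduction over an unramified $K$ and $p\ge5$, a space of dimension at least $h$ survives in degree two. This is exactly the range in which $c_K=0$. Our bound $c_K$ comes from Faltings' extension \cite{Fal} and antisymmetrisation as in \cite{DI}. The examples in Theorem \ref{thm:sharp}(1) use the Godeaux--Serre construction together with a map of group schemes that degenerates modulo $p$, a device used for other purposes in \cite[\S2]{BMS1} and \cite{LL}.

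\begin{remark}
We do not decide whether a surface with good reduction and $h>0$ always has a class of order $p$ that is not geometrically boring. For bad reduction we do not determine $\Br(X_\Kb)^{\gb}$.
\end{remark}

\subsection{Strategy}
We avoid proper models and work on one small $p$-adic ball in $X$. If a Brauer class vanishes on the strict henselisation at the generic point of the special fibre of the ball, then the $2$-form attached to it by $\HT$ is highly divisible by $p$. So non-zero forms give classes that survive there.

To pass from survival to values at points, we use the formulae of \cite{BN} in terms of Kato's refined Swan conductor. On a proper model this conductor lies in a fixed finite-dimensional space, which is how \cite{ANP} obtains uniformity in $F$. On a ball, a convexity argument bounds its degree independently of $F$. A character sum estimate then shows that the joint evaluation map is equidistributed.

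\subsection{Organisation of the paper}
Section \ref{sec:eval} proves equidistribution, and Section \ref{sec:HT} estimates the Hodge--Tate map. Section \ref{sec:Ainf} uses $\Ainf$-cohomology; it is needed only for Theorem \ref{thm:main}(2) and the second half of Theorem \ref{thm:corank}. Section \ref{sec:proof} assembles the proofs, and Section \ref{sec:examples} constructs the examples.

\subsection{Conventions}
We put $d=\dim X$. The letters $L,F$ denote finite extensions of $K$ inside $\Kb$, and ``for large $F$'' means for all $F$ containing a suitable $L$. Limits over $F$ are taken in this sense. The residue field of $F$ is $k_F$, of cardinality $q_F$. We fix a generator $\epsilon=(1,\zeta_p,\dots)$ of $\Z_p(1)$ and use it to drop Tate twists when the Galois action plays no role. We put $T=\H^2(X_\Kb,\Z_p(1))$. For $t\in T$, we write $t/p^m$ for the image of $t\bmod p^m$ in $\Br(X_\Kb)[p^m]$.

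\section{Equidistribution of evaluation maps}\label{sec:eval}
\subsection{Charts and Swan conductors}
A \emph{chart} is a smooth separated $\O_K$-scheme $\U$ of finite type with geometrically integral special fibre $U$, together with an open immersion $\U_K\subseteq X$. For $P\in\U(\O_K)$, let $P_0\in U(k)$ be its reduction, and let $B(P,i)$ be the set of points congruent to $P$ modulo $\pi^i$, where $\pi$ is a uniformiser. Every $P\in X(K)$ is an integral point of some chart. Indeed, apply N\'eron smoothening \cite[\S3.1]{BLR} to an affine model on which $P$ is integral, pass to the smooth locus, and delete the components of the special fibre not meeting $P$.

Blow up $P_0$ and remove the strict transform of $U$. The result is a chart $\U'$, the \emph{dilatation} of $\U$ along $P$. If $x_1,\dots,x_d$ are \'etale coordinates vanishing along $P$, the special fibre of $\U'$ is $\mathbb A^d_k$ with coordinates $y_j=x_j/\pi$. We have $\U'(\O_K)=B(P,1)$, and the set $B(Q,i)$ for $\U'$ is the set $B(Q,i+1)$ for $\U$. A chart obtained as a dilatation is called a \emph{ball}.

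Let $\mathcal K_F$ be the fraction field of the strict henselisation of $\U_{\O_F}$ at the generic point of its special fibre. Put $\mathcal K=\varinjlim_F\mathcal K_F$, and let
\[
\res_\U\colon\Br(X_\Kb)\longrightarrow\Br(\mathcal K)
\]
be the restriction map. Its target is $p$-primary.

We recall Kato's theory \cite{Kato} from \cite[\S\S2--3]{BN}. The group $\Br(\U_F)$ has an exhaustive increasing filtration $(\fil_s)_{s\ge0}$, and $\fil_0$ is the kernel of restriction to $\mathcal K_F$. The least $s$ with $\A\in\fil_s$ is the \emph{Swan conductor} of $\A$. For $s>0$, the \emph{refined Swan conductor}
\[
\rsw_s(\A)=\pi_F^{-s}(\alpha+\beta\wedge d\log\pi_F),\qquad \alpha\in\H^0(U_{k_F},\Omega^2),\quad \beta\in\H^0(U_{k_F},\Omega^1),
\]
is injective on $\fil_s/\fil_{s-1}$. We use the following facts.

\begin{enumerate}
\item[(S1)] An extension $F'/F$ of ramification index $e$ sends $\fil_s$ into $\fil_{es}$, compatibly with $\rsw$. In particular it multiplies $\alpha$ by a non-zero constant.
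\item[(S2)] If $\A\in\fil_0$, then $\A$ evaluates to zero on $\U(\O_{F'})$ for large $F'$. If $\U$ is proper, $\A$ moreover extends to $\Br(\U_{\O_{F'}})$. Indeed, an extension multiplies the residue of $\A$ by its ramification index, so we may assume that the residue is zero and apply \cite[Theorem A(1), Corollary 3.7]{BN}; compare \cite[\S2.2]{ANP}.
\item[(S3)] \cite[Theorem B]{BN} Let $s>0$, $\A\in\fil_s$ and $P\in\U(\O_F)$. For $Q\in B(P,s)$, with associated tangent vector $\overrightarrow{PQ}$ at $P_0$,
\[
\inv\A(Q)=\inv\A(P)+\tfrac1p\Tr_{k_F/\mathbb F_p}\beta_{P_0}(\overrightarrow{PQ}).
\]
If $\beta=0$ and $\alpha_{P_0}\neq0$, then $\A$ takes $p$ distinct values on $B(Q,s-1)$ for some $Q\in B(P,1)$.
\item[(S4)] \cite[Theorem 7.1]{Kato} Let $\mathcal W$ be regular, flat and of finite type over $\O_F$, with special fibre $D=D_1+D_2$ a sum of two smooth divisors meeting transversally. Let $\A\in\Br(\mathcal W_F)$ have Swan conductor $s_i$ along $D_i$, with $s_1>0$. Then its refined Swan conductor along $D_1$ is a global section of $\Omega^2_{\mathcal W}(\log D)(s_1D_1+s_2D_2)|_{D_1}$. Equivalently, with $\Delta=D_1\cap D_2$, the forms $\alpha,\beta$ are sections of $\Omega^\bullet_{D_1}(\log\Delta)((s_2-s_1)\Delta)$.
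\end{enumerate}
Statement (S4) is applied in this form to blow-ups in \cite[\S8]{BN}.

\subsection{The degree of the refined Swan conductor}
Grade the polynomial differential forms on $\mathbb A^d$ by giving $y_j$ and $dy_j$ weight $1$. When the special fibre is $\mathbb A^d$ and $\A$ has Swan conductor $s>0$, the \emph{weights} of $\A$ are the weights occurring in $\alpha$ or $\beta$. They are positive, and those occurring in $\alpha$ are at least $2$.

\begin{lemma}\label{lem:weights}
Let $\U'$ be the dilatation along $P$ of a chart $\U$ over $\O_F$. Let $s,s'$ be the Swan conductors of $\A\in\Br(X_F)$ on $\U,\U'$.
\begin{enumerate}
\item If $s'>0$, the weights of $\A$ on $\U'$ are at most $s-s'$.
\item If $s>0$ and $\U$ is itself a dilatation along $P$, the weights of $\A$ on $\U$ are at least $s-s'$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the coordinates $y_1$ and $u_j=y_j/y_1$, a form of weight $w$ is $y_1^w(\eta+\eta'\wedge d\log y_1)$, with $\eta,\eta'$ forms in the $u_j$. Consider the order of vanishing of a polynomial form as a section of the logarithmic differentials. Along the hyperplane at infinity it is minus the greatest weight. Along the exceptional divisor over the origin it is the least weight.

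Now apply (S4) to the blow-up of $\U$ at $P_0$. For (1), take $D_1$ to be the exceptional divisor $\mathbb P^d$, in which $\Delta$ is the hyperplane at infinity. For (2), take $D_1$ to be the strict transform of $\mathbb A^d$, in which $\Delta$ is the exceptional divisor over the origin.
\end{proof}

\begin{proposition}\label{prop:degree}
Let $\U$ be a ball and $\A\in\Br(X_L)$. The weights of $\A_F$ on $\U_{\O_F}$ are bounded independently of $F/L$.
\end{proposition}
\begin{proof}
Let $\U$ be the dilatation of the chart $\mathcal V$ along $P$, and put $e=e(F/K)$. Starting from $\U_0=\mathcal V_{\O_F}$, let $\U_{i+1}$ be the dilatation of $\U_i$ along $P$ over $\O_F$. Then $\U_e=\U_{\O_F}$. Let $s_i$ be the Swan conductor of $\A_F$ on $\U_i$. We may assume $s_e>0$, and then all $s_i$ are positive by Lemma \ref{lem:weights}(1).

For $1\le i\le e$, let $w_i$ be the greatest weight on $\U_i$. The lemma gives $w_i\le s_{i-1}-s_i$, and also $s_i-s_{i+1}\le w_i$ for $i<e$. Therefore $w_e\le w_{e-1}\le\dots\le w_1$, and
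\[
e\,w_e\le\sum_{i=1}^e(s_{i-1}-s_i)\le s_0 .
\]
By (S1), $s_0/e$ is bounded independently of $F$.
\end{proof}

\subsection{Character sums}
Give $\U(\O_F)$ the probability measure that is uniform on each finite set $\U(\O_F/\pi_F^i)$.

\begin{theorem}\label{thm:equi}
Let $\U$ be a ball or a smooth proper model of $X$. Let $\mathcal B\subseteq\Br(X_L)$ be a finite subgroup, and let $\mathcal B_0$ be the kernel of $\res_\U$ on $\mathcal B$. For large $F$, the image of the evaluation map
\[
\U(\O_F)\longrightarrow\Hom(\mathcal B,\Q/\Z)
\]
is exactly $\Hom(\mathcal B/\mathcal B_0,\Q/\Z)$. The induced measure on this group tends to the uniform measure.
\end{theorem}
\begin{proof}
By (S2), $\mathcal B_0$ evaluates to zero for large $F$. By Fourier inversion on $\mathcal B/\mathcal B_0$, it is enough to prove, for $\A\in\mathcal B\setminus\mathcal B_0$, that
\[
I_F=\int_{\U(\O_F)}\exp\big(2\pi\sqrt{-1}\,\inv\A(P)\big)\,dP
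\]
tends to $0$. The Swan conductor $s$ of $\A_F$ is positive for every $F$; let $(\alpha,\beta)$ be as above.

If $\alpha$ or $\beta$ is non-zero, the proportion of points of $U(k_F)$ at which it vanishes is $O(q_F^{-1})$, uniformly in $F$. For a ball this follows from Proposition \ref{prop:degree}, since a non-zero polynomial of degree at most $w$ vanishes on a proportion at most $w/q_F$ of $k_F^d$. For a proper model it follows from the Lang--Weil estimates, since the zero loci of non-zero global forms lie in a bounded family of proper closed subsets of $U$.

Suppose first that $\beta\neq0$. By (S3), the integral over $B(P,s)$ vanishes whenever $\beta_{P_0}\ne0$. Hence $|I_F|$ is at most the proportion of zeros of $\beta$, which is $O(q_F^{-1})$.

Suppose next that $\beta=0$ and $s\ge3$. Let $P$ satisfy $\alpha_{P_0}\ne0$, and let $s',\alpha',\beta'$ be the invariants of $\A$ on the dilatation $\U'$ along $P$ over $\O_F$. We claim that $\beta'\ne0$ and that its weights are at most $2$. By the last part of (S3), $\A$ is non-constant on some set $B(Q,s-2)$ for $\U'$. If $s'\le s-2$, the first part of (S3), applied to $\fil_{s-2}$ on $\U'$, forces $s'=s-2$ and $\beta'\ne0$. If $s'>s-2$, then the weights are at most $1$ by Lemma \ref{lem:weights}(1), so $\alpha'=0$ and again $\beta'\ne0$. In both cases Lemma \ref{lem:weights}(1) completes the claim.

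Thus the coefficients of $\beta'$ have degree at most $1$. By the previous case, the average of the integrand over $\U'(\O_F)=B(P,1)$ has absolute value at most $q_F^{-1}$. So again $I_F=O(q_F^{-1})$.

These two cases cover all large $F$. Indeed, either $\alpha=0$ for every $F$, so that $\beta\ne0$; or $\alpha\ne0$ for some $F_0$, and then (S1) gives $s\ge e(F/F_0)$ for all $F\supseteq F_0$.
\end{proof}

\begin{corollary}\label{cor:gb}
If $\X$ is a smooth proper model of $X$, then $\Br(X_\Kb)^{\gb}=\Ker(\res_\X)$.\qed
\end{corollary}
For $p$-torsion classes, this corollary is \cite[Theorem 1.2.1]{ANP}.

\section{The Hodge--Tate map}\label{sec:HT}
\subsection{Divisibility}
Let $W$ be a smooth rigid space over $\Cp$. The higher direct images of $\widehat\O$ from the pro-\'etale to the \'etale site are the sheaves $\Omega^i(-i)$. This identification is compatible with products and sends the Kummer class of a unit $x$ to $d\log x$ \cite[Proposition 3.23, Lemma 3.24]{Sch2}. The edge map
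\[
\HT\colon\H^2(W,\widehat\O)\longrightarrow\H^0(W,\Omega^2)
\]
is therefore functorial in $W$.

For $W=X_\Cp^{\mathrm{an}}$, the map $T\otimes\O_\Cp\to\H^2(W,\widehat\O^+)$ is an almost isomorphism \cite[Theorem 5.1]{Sch1}, and the Hodge--Tate spectral sequence degenerates \cite[Theorem 13.3]{BMS1}. This defines the map $\HT$ of the introduction, and shows that $\HT(T)$ spans $\H^0(X_\Cp,\Omega^2)$.

A chart $\U$ defines a norm $\|\cdot\|_\U$ on $\H^0(X_\Cp,\Omega^2)$. To define it, write a form in \'etale coordinates near the generic point of the special fibre, and take the largest Gauss norm of its coefficients. This norm is unchanged on passing to an \'etale $\U$-scheme with non-empty special fibre.

\begin{proposition}\label{prop:div}
Let $\U$ be a chart and $t\in T$. If $\res_\U(t/p^m)=0$, then $\|\HT(t)\|_\U\le|p|^m$.
\end{proposition}
\begin{proof}
Since $\H^2(\mathcal K,\mu_{p^m})=\Br(\mathcal K)[p^m]$, the class $t\bmod p^m$ vanishes on $\mathcal V_\Kb$ for some affine \'etale $\U_{\O_F}$-scheme $\mathcal V$ with non-empty special fibre. After shrinking $\mathcal V$ and enlarging $F$, we may assume that this fibre is geometrically integral and that $\mathcal V$ is \'etale over a torus with coordinates $x_1,\dots,x_d$. Let $R$ be the $p$-adic completion of $\O(\mathcal V_{\O_\Cp})$ and $W$ its generic fibre. Then $t|_W=p^mt'$ for some $t'\in\H^2(W,\widehat\Z_p)$. It suffices to show that $\HT(t')$ has norm at most $1$.

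Let $R_\infty$ be the perfectoid ring obtained by adjoining all $p$-power roots of the $x_i$. By almost purity, $\H^2(\Z_p^d,R_\infty)\to\H^2(W,\widehat\O^+)$ is an almost isomorphism. Its source is the sum of a torsion module and the $R$-span of the cup products of the Kummer classes of the $x_i$ \cite[Lemma 5.5]{Sch1}. These products map to $d\log x_i\wedge d\log x_j$. Hence $\|a\HT(t')\|\le1$ for all $a\in\m_\Cp$, as required.
\end{proof}

\subsection{A bound in terms of the different}
Let $\delta$ generate $\mathfrak d_K$, and put $\rho=\delta(\zeta_p-1)$. Then $c_K=\lfloor v(2\rho^2)\rfloor$.

\begin{proposition}\label{prop:different}
Let $\X$ be a smooth proper model of $X$. There are $t_1,\dots,t_h\in T$ such that $\|\HT(\sum a_it_i)\|_\X\ge|2\rho^2|$ for all $(a_i)\in\Z_p^h\setminus p\Z_p^h$.
\end{proposition}
\begin{proof}
Let $\lambda$ be the morphism of ringed topoi from the pro-\'etale topos of $X_\Cp^{\mathrm{an}}$, with the sheaf $\widehat\O^+$, to the Zariski topos of $\X$. The $p$-completed cotangent complex of $\widehat\O^+$ over $\Z_p$ is $(\zeta_p-1)^{-1}\widehat\O^+(1)[1]$. Functoriality gives a map
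\[
L\lambda^*L_{\X/\Z_p}\longrightarrow(\zeta_p-1)^{-1}\widehat\O^+(1)[1],
\]
which on local sections sends $d\log x$ to the Kummer class of $x$, up to sign \cite[\S8.2 and Proposition 8.17]{BMS1}.

There is an exact triangle $\O_\X/\delta\to L_{\X/\Z_p}\to\Omega^1_{\X/\O_K}$, and its connecting map is killed by $\delta$. So multiplication by $\delta$ on $\Omega^1_{\X/\O_K}$ lifts to a map $\Omega^1_{\X/\O_K}\to L_{\X/\Z_p}$. Composing with the map above and multiplying by $\zeta_p-1$, we obtain
\[
\kappa\colon\lambda^*\Omega^1_{\X/\O_K}\longrightarrow\widehat\O^+(1)[1].
\]
For a local $1$-form $\eta$, the class $\kappa(\eta)$ corresponds to $\pm\rho\eta$ under the Hodge--Tate identification.

Compose $\kappa\otimes\kappa$ with the map $\Omega^2\to\Omega^1\otimes\Omega^1$ given by $\eta\wedge\eta'\mapsto\eta\otimes\eta'-\eta'\otimes\eta$. This attaches to each $\omega\in\H^0(\X,\Omega^2_{\X/\O_K})$ a class in $\H^2(X_\Cp^{\mathrm{an}},\widehat\O^+)$. Its image under $\HT$ can be computed locally, and equals $\pm2\rho^2\omega$.

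Let $\Theta$ be the $\O_\Cp$-span of $\HT(T)$; it is free of rank $h$. The almost isomorphism recalled above shows that
\[
2\rho^2\,\m_\Cp\cdot\H^0(\X_{\O_\Cp},\Omega^2)\subseteq\Theta .
\]
Now $\H^0(\X_{\O_\Cp},\Omega^2)$ is the unit ball of $\|\cdot\|_\X$, and $\m_\Cp^2=\m_\Cp$. So every form of norm less than $|2\rho^2|$ lies in $\m_\Cp\Theta$. By Nakayama's lemma we can choose the $t_i$ so that the $\HT(t_i)$ form a basis of $\Theta$. Then $\HT(\sum a_it_i)\notin\m_\Cp\Theta$ as soon as some $a_i$ is a unit.
\end{proof}

\section{$\Ainf$-cohomology}\label{sec:Ainf}
In this section $\X$ is a smooth proper model of $X$, with special fibre $Y$.

\subsection{Recollections}
Let $\O^\flat$ be the tilt of $\O_\Cp$, with maximal ideal $\m^\flat$ and fraction field $\mathbb C_p^\flat$. In $\Ainf=W(\O^\flat)$, put $\mu=[\epsilon]-1$, $\xi=\mu/\varphi^{-1}(\mu)$ and $\tilde\xi=\varphi(\xi)$. Let $\mathfrak X$ be the $p$-adic completion of $\X_{\O_\Cp}$, and let $\nu$ be the projection from the pro-\'etale site of its generic fibre to $\mathfrak X_{\text{\'et}}$. Set
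\[
A\Omega=L\eta_\mu R\nu_*\mathbb A_{\mathrm{inf}},\qquad M=\H^2(\mathfrak X,A\Omega).
\]
We use the following results of \cite{BMS1}; see \cite{CK} for the use of the \'etale site in place of the Zariski site.

\begin{enumerate}
\item[(A1)] \cite[Theorems 14.1, 14.3]{BMS1} The complex $R\Gamma(\mathfrak X,A\Omega)$ is perfect, and its cohomology is free after inverting $p$. Modulo $\xi$ it gives de Rham cohomology, and over $W(\bar k)$ it gives crystalline cohomology. The map $A\Omega\to R\nu_*\mathbb A_{\mathrm{inf}}$ identifies $R\Gamma(\mathfrak X,A\Omega)[1/\mu]$ with $R\Gamma(X_\Kb,\Z_p)\otimes\Ainf[1/\mu]$, compatibly with $\varphi$.
\item[(A2)] \cite[Lemma 6.9]{BMS1} For $i\geq 0$ there is a map $\tau_{\le i}R\nu_*\mathbb A_{\mathrm{inf}}\to A\Omega$ whose composite to $R\nu_*\mathbb A_{\mathrm{inf}}$ is multiplication by $\mu^i$. Since $\varphi$ identifies $A\Omega$ with $L\eta_{\tilde\xi}A\Omega$, the same lemma gives $\tilde\xi^2M\subseteq\varphi(M)$. Hence $\psi=\xi^2\varphi^{-1}$ preserves the image of $M$ in $T\otimes\Ainf[1/\mu]$.
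\item[(A3)] \cite[Corollary 4.17, Theorem 14.5]{BMS1} Suppose that $\H^2_\crys(Y_{\bar k})$ and $\H^3_\crys(Y_{\bar k})$ are torsion-free. Then $\H^i(\mathfrak X,A\Omega)$ and $\H^i(X_\Kb,\Z_p)$ are free for $i=2,3$, and $M\otimes W(\bar k)=\H^2_\crys(Y_{\bar k})$.
\end{enumerate}

\subsection{Classes of order $p$}
The following is the degree-two part of the familiar relation, due to Mazur and Ogus, between Frobenius and the Hodge filtration.

\begin{lemma}\label{lem:crys}
Under the hypothesis of Theorem \ref{thm:main}(2), the groups $\H^2_\crys(Y_{\bar k})$ and $\H^3_\crys(Y_{\bar k})$ are torsion-free. Moreover, the reduction modulo $p$ of the operator $p^2\varphi^{-1}$ on $\H^2_\crys(Y_{\bar k})$ has rank $h$.
\end{lemma}
\begin{proof}
We have
\[
b_2(X)\le\dim\H^2_\dR(Y)\le\sum_{i+j=2}\dim\H^j(Y,\Omega^i)=b_2(X).
\]
Equality on the left gives torsion-freeness, by universal coefficients. Equality on the right shows that neither the Hodge nor the conjugate spectral sequence has a non-zero differential entering or leaving total degree $2$. So global $2$-forms are closed and inject into $\H^2_\dR(Y_{\bar k})$, and the Cartier operator induces a surjection $\H^2_\dR(Y_{\bar k})\to\H^0(Y_{\bar k},\Omega^2)$.

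On the de Rham--Witt complex, $\varphi$ equals $p^i\mathrm F$ in degree $i$, and closed forms lie in the image of the injective operator $\mathrm F$ \cite[I.3]{Ill}. The maps $p\mathrm V,\mathrm V,\mathrm F^{-1}$ in degrees $0,1,2$ therefore define an endomorphism of $\tau_{\le2}W\Omega^\bullet$, and it induces $p^2\varphi^{-1}$ on $\H^2$. After projection to $\Omega^\bullet$, it vanishes in degrees $0,1$ and is the Cartier operator in degree $2$. So modulo $p$ it is the composite $\H^2_\dR\to\H^0(\Omega^2)\to\H^2_\dR$, which has rank $h$.
\end{proof}

\begin{proposition}\label{prop:modp}
Under the hypothesis of Theorem \ref{thm:main}(2), the kernel $\overline T_0$ of the map $T/p\to\Br(\mathcal K)$, $t\mapsto\res_\X(t/p)$, has codimension at least $h$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:crys} and (A3), we have $T/p=\H^2(X_\Kb,\mu_p)$, and $\overline M=M/p=\H^2(\mathfrak X,A\Omega/p)$ is an $\O^\flat$-lattice in $T/p\otimes\mathbb C_p^\flat$. As $\overline M$ is bounded and stable under $\varphi$, it lies in $T/p\otimes\O^\flat$. Put $\varpi=\epsilon^{1/p}-1$, so that $\mu$ and $\xi$ reduce to $\varpi^p$ and $\varpi^{p-1}$.

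We first show that $\varpi^p\overline T_0\subseteq\overline M$. By (S2), and since line bundles extend to $\X$, each element of $\overline T_0$ comes, for large $F$, from
\[
\H^2_{\mathrm{fl}}(\X_{\O_F},\mu_p)=\H^2_{\text{\'et}}(\X_{\O_F},\Gm[-1]\otimes^L\Z/p).
\]
The Kummer map and (A2) give maps $\Gm[-1]\to\tau_{\le1}R\nu_*\widehat\Z_p\to A\Omega$ on $\mathfrak X_{\text{\'et}}$, whose composite to $R\nu_*\mathbb A_{\mathrm{inf}}$ is $\mu$ times the Kummer map. Derived reduction modulo $p$ gives the inclusion.

Let $M_1=\overline T_0\otimes\O^\flat$ and $M_0=\overline M\cap M_1$. Then $M_0$ is a $\varphi$-stable direct summand of $\overline M$, of rank $\dim\overline T_0$, and
\[
\varpi^pM_1\subseteq M_0\subseteq M_1 .
\]
The image of $M_0$ in $M_1/\m^\flat M_1=\overline T_0\otimes\bar k$ is a subspace stable under the bijection $\varphi$, hence also under $\varphi^{-1}$. Thus $\varphi^{-1}(M_0)\subseteq M_0+\m^\flat M_1$. Since $2p-2\ge p$, it follows that
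\[
\psi(M_0)\subseteq\varpi^{2p-2}M_0+\m^\flat\varpi^{2p-2}M_1\subseteq\m^\flat M_0 .
\]
So the rank of $\psi$ on $\overline M\otimes\bar k$ is at most the codimension of $\overline T_0$. On the other hand, $\xi$ maps to $p$ in $W(\bar k)$, so this rank is $h$ by Lemma \ref{lem:crys}.
\end{proof}

\subsection{The kernel of the Hodge--Tate map}
Let $T^{\gb}$ be the submodule of those $t\in T$ with $\res_\X(t/p^m)=0$ for all $m$.

\begin{proposition}\label{prop:kernel}
The subspace $T^{\gb}[1/p]$ of $T[1/p]$ is the kernel $V_0$ of $\HT$.
\end{proposition}
\begin{proof}
Proposition \ref{prop:div} gives $T^{\gb}[1/p]\subseteq V_0$. Let $M_\Q=M[1/p]$, a free submodule of $T\otimes\Ainf[1/p\mu]$. It suffices to prove that
\[
\dim V_0\le\dim M_\Q^{\varphi=\tilde\xi}\le\operatorname{rank}T^{\gb}.
\]

For the first inequality, note that $\mu^2t\in M_\Q$ for all $t\in T[1/p]$, by (A2). An element $g$ of the Galois group satisfies $g(\mu)/\mu\equiv\chi(g)\bmod\xi$, where $\chi$ is the cyclotomic character. So $t\mapsto\mu^2t$ defines a Galois-equivariant map
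\[
\H^2(X_\Kb,\Q_p(2))\longrightarrow M_\Q/\xi=\H^2_\dR(X)\otimes_K\Cp .
\]
By the Hodge--Tate decomposition, $V_0(1)\otimes\Cp$ is a sum of copies of $\Cp(1)$ and $\Cp(2)$. By Tate's theorem, the map vanishes on $V_0(1)$.

Thus, for $t\in V_0$, the element $x=\mu^2t$ lies in $\xi M_\Q$. Since $\psi(x)=x$, it lies in $\varphi^{-j}(\xi)M_\Q$ for every $j\ge0$. The $\varphi^{-j}(\xi)$ generate distinct principal prime ideals of $\Ainf$ not containing $p$, and their intersection is $(\mu)$ by \cite[Lemma 3.23]{BMS1}. Hence $\mu t\in M_\Q$, and $\varphi(\mu t)=\tilde\xi\mu t$. This proves the first inequality.

For the second, we use the first step $\mathcal N$ of the Nygaard filtration \cite[Theorems 15.3, 17.2]{BS}. It is the fibre of a map $A\Omega\to\O_{\mathfrak X}$, and $\varphi$ modulo $\tilde\xi$ factors as $A\Omega\to\O_{\mathfrak X}\to A\Omega/\tilde\xi$. On $\H^2$, after inverting $p$, the last arrow is the map $\H^2(X_\Cp,\O)\to\H^2(X_\Cp^{\mathrm{an}},\widehat\O)$. This is injective because the Hodge--Tate spectral sequence degenerates.

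So every $y\in M_\Q$ with $\varphi(y)=\tilde\xi y$ lifts to some $\tilde y\in\H^2(\mathfrak X,\mathcal N)[1/p]$. The divided Frobenius $\varphi_1\colon\mathcal N\to A\Omega$ satisfies $\tilde\xi\varphi_1(\tilde y)=\varphi(y)$, whence $\varphi_1(\tilde y)=y$.

By \cite[Theorem 10.1]{BMS2}, the fibre of $\varphi_1-1\colon\mathcal N/p^m\to A\Omega/p^m$ is $\tau_{\le1}R\nu_*\Z/p^m$, compatibly in $m$. The cohomology groups of this complex in degrees at most $2$ are finite. Therefore $\tilde y$ comes from
\[
\Big(\varprojlim_m\H^2(\mathfrak X,\tau_{\le1}R\nu_*\Z/p^m)\Big)[1/p].
\]
The $m$-th term is the kernel of $\H^2(X_\Kb,\Z/p^m)\to\H^0(\mathfrak X,R^2\nu_*\Z/p^m)$. The stalk of this sheaf at the geometric generic point is $\H^2(\mathcal K,\Z/p^m)$ by \cite[Theorem 3.5.13]{Hub}. So the limit embeds in $T^{\gb}$, and the second inequality follows.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}
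\subsection{From cohomology classes to Brauer classes}
\begin{lemma}\label{lem:criterion}
Let $\U$ be a ball or a smooth proper model of $X$. Let $t_1,\dots,t_l\in T$ and $c\ge0$. Assume that $\res_\U\big((\sum a_it_i)/p^{c+1}\big)\neq0$ for all $(a_i)\in\Z_p^l\setminus p\Z_p^l$. Then for each $n\ge1$ there are $L$ and $\A_1,\dots,\A_l\in\Br(X_L)[p^{n+c}]$ whose joint evaluation on $\U(\O_F)$ has image $\Br(F)[p^n]^l$ for every $F/L$.
\end{lemma}
\begin{proof}
The $t_i$ define a map $(\Q_p/\Z_p)^l\to\Br(X_\Kb)$. The kernel of its composite with $\res_\U$ has no element of order $p^{c+1}$, so it is killed by $p^c$. The image of the composite is therefore isomorphic to $(\Q_p/\Z_p)^l$.

Choose a $\Z/p^n$-basis of the $p^n$-torsion of this image, and lift it to $(\Q_p/\Z_p)^l$. The lifts are killed by $p^{n+c}$. Their images in $\Br(X_\Kb)$ descend to classes $\A_i\in\Br(X_L)[p^{n+c}]$ for some $L$. If $\mathcal B$ is the group generated by the $\A_i$, then $\mathcal B/\mathcal B_0$ is free over $\Z/p^n$ on the $\A_i$. Apply Theorem \ref{thm:equi} and enlarge $L$.
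\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:corank}}
Let $X$ be arbitrary. After a finite extension, $X$ has a rational point, and hence a ball $\U$. Choose $t_1,\dots,t_r\in T$ whose images under $\HT$ are linearly independent over $\Q_p$. The continuous function $\|\HT(\sum a_it_i)\|_\U$ does not vanish on the compact set $\Z_p^r\setminus p\Z_p^r$. So it exceeds $|p|^{c+1}$ there for some $c\ge0$. Proposition \ref{prop:div} now verifies the hypothesis of Lemma \ref{lem:criterion}. As $r\ge h$, this proves the first assertions of both theorems.

Now let $\X$ be a smooth proper model, and take $\U=\X$, so that $\U(\O_F)=X(F)$. The classes of Proposition \ref{prop:different} satisfy the hypothesis of Lemma \ref{lem:criterion} with $c=c_K$, by Proposition \ref{prop:div} and the inequality $|2\rho^2|>|p|^{c_K+1}$. This proves Theorem \ref{thm:main}(1). For (2), Proposition \ref{prop:modp} provides $t_1,\dots,t_h$ that are linearly independent in $(T/p)/\overline T_0$, and we apply the lemma with $c=0$.

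Finally, $\Br(X_\Kb)/\Br(X_\Kb)^{\gb}$ is the image of $\res_\X$ by Corollary \ref{cor:gb}, so it is $p$-primary. The image of $T\otimes\Q_p/\Z_p$ has finite index in it, by the Kummer sequence. This divisible subgroup has corank at most $r$ by Proposition \ref{prop:kernel}, and at least $r$ by the argument of the first paragraph applied to $\X$. This gives the isomorphism in Theorem \ref{thm:corank}. It also rules out $r+1$ classes, because for large $n$ the quotient has no subquotient $(\Z/p^n)^{r+1}$.\qed

\subsection{Proof of Corollary \ref{cor:global}}
Apply Theorem \ref{thm:main} over the completion $K$ at the given place. The geometric Brauer group of $Z$ is unchanged under extension of algebraically closed fields of characteristic zero. So the class $\A_1$ agrees, over a large $F$, with a class defined over a number field. By Krasner's lemma, we may enlarge that number field so that it has a completion containing $F$.\qed

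\section{Varieties whose classes of small order are boring}\label{sec:examples}
\subsection{Good reduction: proof of Theorem \ref{thm:sharp}(1)}
Let $K$ be a finite unramified extension of $\Q_p(\mu_{p^N})$. We will enlarge it by unramified extensions when needed. We have $v(\mathfrak d_K)=N-1/(p-1)$, so $m:=c_K=2N+v(2)$.

\subsubsection{A lattice}
If $p$ is odd, let $\Lambda=\Z^2$, and let $H$ be the trivial group. If $p=2$, let $\Lambda$ be the first homology of the complex genus two curve $y^2=x^5-x$, and let $H$ be its automorphism group, of order $48$. In both cases $\Lambda$ carries a unimodular $H$-invariant alternating form $\omega$.

Recall that taking commutators in a central extension identifies $\H^2(\Z_p^a,\Z/p^m)$ with the group of alternating forms on $\Z_p^a$ with values in $\Z/p^m$. The following lemma accounts for the term $v(2)$.

\begin{lemma}\label{lem:bolza}
Let $p=2$. For every class in $\H^2((\Lambda\otimes\Z_2)\rtimes H,\Z/2^m)$, the commutator form $b$ on $\Lambda\otimes\Z_2$ is divisible by $2$.
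\end{lemma}
\begin{proof}
The representation $V$ of $H$ on holomorphic $1$-forms is faithful and two-dimensional, and $H$ is non-abelian, so $V$ is irreducible. The automorphism $(x,y)\mapsto(\zeta_8^2x,\zeta_8y)$ has determinant $-1$ on $V$. Hence $\wedge^2(V\oplus\overline V)$ has one-dimensional invariants, and $(\wedge^2\Lambda^\vee)^H=\Z\omega$.

The form $b$ is $H$-invariant modulo $2^m$. The obstruction to lifting $b\bmod2$ to an integral invariant form is $2^{m-1}$ times the corresponding obstruction for $b$. It vanishes, because $16$ kills the $2$-primary part of $\H^1(H,\wedge^2\Lambda^\vee)$ and $m\ge5$. So $b\equiv0$ or $b\equiv\omega$ modulo $2$.

Reduce the class modulo $2$, and let $\widetilde\Lambda$ be the resulting central extension of $\Lambda\otimes\Z_2$ by $\Z/2$. The group $H$ acts on $\widetilde\Lambda$ by conjugation. The hyperelliptic involution $\iota$ is central in $H$ and acts as $-1$ on $\Lambda$. So $f(x)=\tilde x\,\iota(\tilde x)\in\Z/2$ is independent of the lift $\tilde x$ of $x$. The function $f$ is $H$-invariant and satisfies $f(x+y)=f(x)+f(y)+b(x,y)$.

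If $b\equiv\omega$, then $f$ is an invariant quadratic refinement of the intersection form. It therefore corresponds to an invariant theta characteristic \cite{Mum}. In genus two, this is a Weierstrass point or a partition of the six Weierstrass points into two triples. But $H$ permutes these points as the rotation group permutes the vertices of an octahedron, and its subgroup of index two is already transitive. So there is no invariant point or partition.
\end{proof}

\subsubsection{Construction}
Let $\mathcal E/\O_K$ be an elliptic curve with ordinary reduction. After an unramified extension, the connected part of $\mathcal E[p^N]$ is $\mu_{p^N}$. Let $\mathcal S=\mathcal E\otimes_\Z\Lambda$. The finite \emph{constant} group
\[
G=(\mu_{p^N}(K)\otimes\Lambda)\rtimes H
\]
acts on $\mathcal S$, the first factor acting by translations.

By the Godeaux--Serre construction \cite{Ser}, \cite[\S4.2]{Ray}, there is, after an unramified extension, a smooth complete intersection $\mathcal Z$ of relative dimension $d$ in a projective space over $\O_K$, on which $G$ acts freely through a linear representation. Then
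\[
\X'=(\mathcal S\times\mathcal Z)/G
\]
is smooth and projective over $\O_K$. Write $S,Z,X'$ for the geometric generic fibres. The form $\omega$ gives a non-zero $G$-invariant $2$-form on $S$, and hence a non-zero $2$-form on $X'$.

\subsubsection{The Brauer classes}
Let $T^0\subseteq T_pS$ be the Tate module of the connected part of $\mathcal S[p^\infty]$. It is a direct summand, and it is $H$-equivariantly isomorphic to $\Lambda\otimes\Z_p$. Let $\widetilde S$ be the inverse limit of copies of $S$ along multiplication by $p$. Then $\widetilde S\times Z\to X'$ is a pro-\'etale Galois cover with group
\[
\Pi=(T_pS+p^{-N}T^0)\rtimes H .
\]
With coefficients in $\Z/p^m$, the scheme $\widetilde S$ has the cohomology of a point. Moreover $\H^1(Z)=0$, and $\H^2(Z)$ is generated by the class of $\O(1)$, which descends to $X'$. By the Hochschild--Serre spectral sequence, every class in $\Br(X')[p^m]$ comes from some $\gamma\in\H^2(\Pi,\Z/p^m)$.

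Let $b$ be the commutator form of $\gamma$ on $T_pS+p^{-N}T^0$. The pull-back of $\gamma$ to $S\times Z$ comes from the class in $\H^2(S,\Z/p^m)$ given by $b|_{T_pS}$. For $x,y\in T^0$,
\[
b(x,y)=p^{2N}b(p^{-N}x,p^{-N}y)=0\quad\text{in }\Z/p^m .
\]
This is clear for odd $p$. For $p=2$ it follows from Lemma \ref{lem:bolza}, applied to the subgroup $p^{-N}T^0\rtimes H$.

Thus $b|_{T_pS}$ is a sum of cup products $a\cup a'$, with $a,a'\in\Hom(T_pS,\Z/p^m)$ and $a(T^0)=0$. Such a class $a$ is killed by a finite \'etale cover of $\mathcal S_{\O_\Kb}$. Hence every class in $\Br(X')[p^m]$ vanishes on the generic fibre of a finite \'etale cover of $\X'_{\O_\Kb}$.

Finally, after an unramified extension, use Bertini's theorem on the special fibre to choose a smooth complete intersection $\X\subseteq\X'$ of relative dimension $d$. Let $X$ be its generic fibre. Since $d\ge3$, the Lefschetz theorem shows that $h>0$ and that $\Br(X')[p^m]\to\Br(X_\Kb)[p^m]$ is surjective. So $\res_\X$ vanishes on $\Br(X_\Kb)[p^m]$, and Corollary \ref{cor:gb} concludes the proof.\qed

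\subsection{Surfaces: proof of Theorem \ref{thm:sharp}(2)}
Put $n=p^N$, $K=\Q_p(\mu_n)$ and $Q=p^n$, and identify $\mu_n$ with $\Z/n$. Let $E$ be the Tate curve $\Gm/Q^\Z$. The group $\H^1(E_\Kb,\Z/n)$ is generated by the classes $\chi_1,\chi_2$ of the covers
\[
\Gm/Q^{n\Z}\to E,\quad w\mapsto w,\qquad\text{and}\qquad\Gm/p^\Z\to E,\quad w\mapsto w^n .
\]
At a point $z\in E(F)=F^\times/Q^\Z$, we have $\chi_1(z)=0$, and $\chi_2(z)$ is the class of $z$ in $F^\times/F^{\times n}$.

Let $u=1+p^{4N+1}$, and set
\[
\theta(z)=\prod_{j\ge0}(1-Q^jz)\prod_{j\ge1}(1-Q^j/z),\qquad g(z)=\frac{\theta(z/u^n)\,\theta(z)^{n-1}}{\theta(z/u)^n}.
\]
Since $\theta(Qz)=-z^{-1}\theta(z)$, the function $g$ is a rational function on $E$, with divisor $[u^n]+(n-1)[1]-n[u]$. Let $C\to E$ be the smooth projective $\Z/n$-cover whose class in $\H^1(K(E),\Z/n)$ is the sum of $\chi_2$ and the Kummer class of $g$. It is totally ramified above $1$ and $u^n$, and \'etale elsewhere. Write $G$ for its Galois group.

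\begin{lemma}\label{lem:curve}
The pull-backs of $\chi_1,\chi_2$ generate $\H^1(C_\Kb,\Z/n)^G$, and they vanish at every point of $C(F)$, for every $F$.
\end{lemma}
\begin{proof}
The group $G$ fixes a point of $C$. Rigidifying an invariant $\Z/n$-torsor at this point makes it $G$-equivariant. So, away from the ramification points, the torsor descends to $E_\Kb\setminus\{1,u^n\}$. Subtracting a multiple of the class of $C\to E$, we may assume that its residue at $u^n$ is zero. The other residue is then zero too. This proves the first assertion.

For the second, only $\chi_2$ needs an argument. Let $z$ be the image of a point of $C(F)$, represented with $|Q|<|z|\le1$. By Hensel's lemma, every $y\in F$ with $|y-1|<|n|^2$ is an $n$-th power. So we may assume $|z-1|\ge|n|^2$. Then $z\ne1,u,u^n$, and $zg(z)\in F^{\times n}$ because $z$ lifts to $C(F)$. Comparing the products factor by factor gives, for $w\in\{u,u^n\}$,
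\[
|\theta(z/w)/\theta(z)-1|\le|u-1|/|n|^2<|n|^2 .
\]
Hence $g(z)$ is an $n$-th power, and so is $z$.
\end{proof}

Let a generator of $G$ act on $E$ as translation by the point $p$, which has order $n$. Put
\[
X=(E\times C)/G .
\]
This is a smooth projective surface, and $\H^0(X,\Omega^2)=\H^0(E,\Omega^1)\otimes\H^0(C,\Omega^1)^G$ has dimension one. The map $E(F)\to(E/G)(F)=F^\times/p^\Z$ is surjective for every $F$. Since $E\times C=X\times_{E/G}E$, so is the map $E(F)\times C(F)\to X(F)$.

Take a class in $\Br(X_\Kb)[n]$, lift it to $\H^2(X_\Kb,\Z/n)$, and pull it back to $E\times C$. The result is $G$-invariant, and $G$ acts trivially on $\H^1(E_\Kb,\Z/n)$. By the K\"unneth formula and Lemma \ref{lem:curve}, the pulled-back Brauer class is
\[
a_1\cup\chi_1+a_2\cup\chi_2,
\]
where the $a_i$ come from the factor $E$ and the $\chi_i$ from the factor $C$. This identity holds over every large $F$. By Lemma \ref{lem:curve}, the right-hand side vanishes at every point of $E(F)\times C(F)$. So the original class evaluates to zero on $X(F)$ for all large $F$.\qed

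\end{document}
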